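# Heat kernels at the fibred ends of locally symmetric spaces: approximation of $L^2$-torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the regularized analytic torsion of arithmetic locally symmetric manifolds of finite volume and arbitrary rank. For strongly acyclic coefficients we show that its logarithm, divided by the volume, converges to the $L^2$-torsion, with an error bounded by a negative power of the level. This proves a conjecture of Matz and Müller for all connected reductive groups over $\mathbb Q$. The proof compares the heat kernel with its models at the fibred boundary faces, uniformly in time and level. It needs no estimates for intertwining operators or for the global coefficients of the trace formula.

**Contents**

1. Introduction and statement of the main results
2. Preliminaries on locally symmetric spaces and regularized traces
3. Outline of the argument
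4. Step 1: Model kernels at the boundary faces
5. Step 2: Comparison of the kernel with its models
6. Step 3: Uniform estimates in level and time

## 1. Introduction and statement of the main results

Let $G$ be a connected reductive group over $\mathbb Q$ and let $X$ be the symmetric space of $G(\mathbb R)^1$. Every neat compact open subgroup $K\subset G(\mathbb A_f)$ defines a manifold of finite volume
$$X(K)=G(\mathbb Q)\backslash \bigl(X\times G(\mathbb A_f)\bigr)/K,$$
whose ends are iterated fibrations with nilmanifolds as fibres. A finite-dimensional representation $V$ of $G(\mathbb R)^1$ defines a flat bundle on $X(K)$. We ask whether its analytic torsion per unit volume approaches the $L^2$-torsion $t^{(2)}_X(V)$ as $K$ shrinks.

Throughout, $V$ is strongly acyclic, which for irreducible $V$ means that it is not isomorphic to its twist by the Cartan involution. The earlier results fall into three groups, according to the geometry at infinity.

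### 1.1. Compact quotients

For compact quotients whose injectivity radius tends to infinity, the convergence was proved by Bergeron and Venkatesh [BV, Theorem 4.5]. They also showed that $t_X^{(2)}(V)\ne0$ exactly when the fundamental rank of $X$ is one. With Müller's equality of analytic and Reidemeister torsion, this gave exponential growth of torsion in the homology of cocompact arithmetic groups.

### 1.2. Cusps and fibred cusps

On a non-compact quotient the heat operator is in general not of trace class, and its trace has to be regularized. For hyperbolic manifolds of finite volume, convergence theorems are due to Müller and Pfaff [MP] and to Raimbault [Ra].

The heat kernel of a fibred cusp was constructed by Vaillant [Va], and the corresponding analytic torsion was studied by Albin, Rochon and Sher [ARS]. Müller and Rochon [MR] applied this analysis to $\mathrm{SL}_2$ over number fields.

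### 1.3. Spaces of higher rank

Matz and Müller [MM17, MM23] defined a regularized analytic torsion $T_{X(K)}(V)$ in any rank, using the geometric side of Arthur's trace formula. Write $K_j\to1$ if every compact open subgroup contains all but finitely many $K_j$.

**Conjecture 1.1** ([MM23, Conjecture 1.4]). *If $V$ is strongly acyclic and $K_j\to1$, then*
$$\lim_{j\to\infty}\frac{\log T_{X(K_j)}(V)}{\operatorname{vol}X(K_j)}=t^{(2)}_X(V).$$

They proved this limit for principal congruence subgroups of $\mathrm{GL}_n$ and $\mathrm{SL}_n$ in [MM20], and for arbitrary sequences in $\mathrm{SL}_3$ in [MM23]. Their general result [MM23, Theorem 1.5] has two restrictions.

First, the intertwining operators of $G$ must have the properties (TWN) and (BD) of Finis, Lapid and Müller [FLM]. The property (TWN) rests on the theory of automorphic $L$-functions and is known only for certain groups.

Second, the $K_j$ may vary only at a fixed finite set of primes, because the global coefficients of the trace formula have not been estimated in general.

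More recently, Berland [Be] obtained refined asymptotics for a family of groups and applied them to cohomology in $\mathbb Q$-rank one.

### 1.4. Main result and structure of the paper

We remove both restrictions and obtain a rate of convergence. The level $\operatorname{lev}(K)$ is introduced in Definition 2.1. It tends to infinity when $K\to1$. The following theorem is proved as Corollary 6.5.

**Theorem 1.2.** *Let $G$ be any connected reductive group over $\mathbb Q$, let $V$ be strongly acyclic, and let $K_0\subset G(\mathbb A_f)$ be a compact open subgroup. There are $C,\delta>0$ such that every neat open subgroup $K\subset K_0$ satisfies*
$$\left|\frac{\log T_{X(K)}(V)}{\operatorname{vol}X(K)}-t^{(2)}_X(V)\right|\le C\operatorname{lev}(K)^{-\delta}.$$
*In particular, Conjecture 1.1 holds. If $G$ is almost $\mathbb Q$-simple and simply connected, then $\operatorname{lev}(K)$ may be replaced by $\operatorname{vol}X(K)$.*

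Examples with non-zero limit include arbitrary neat congruence subgroups of $\mathrm{SL}_4(\mathbb Z)$. They also include the spin groups of all rational quadratic forms of signature $(p,q)$ with $pq$ odd, quasi-split or not.

Our argument has a parallel in the heat kernel construction of Talebi and Vertman [TV]. At a fibred boundary face they start from a model, the product of a Euclidean heat kernel with a heat kernel in fewer variables, and arrive at an error that vanishes to infinite order.

Here the faces correspond to parabolic subgroups, and the models are constant terms along the fibres. The Euclidean factor of the models makes the truncated heat trace a polynomial in the height of truncation, up to a small error. Our fibres collapse, so the calculus of [TV] does not apply directly. We estimate the error by Arthur's method [Ar78, Ar85], see also [FL16].

The closest earlier estimate is due to Finis and Lapid [FL18b]. They bound the geometric side by a negative power of the level for test functions with fixed compact support. As in [FLM, FL18b], we recover Arthur's polynomial from truncated integrals by interpolation, and we use the main volume estimate of [FL18a]. We add three things.

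- We make the dependence on the support explicit. This allows us to treat the heat kernel for times comparable to the logarithm of the level.
- For larger times we apply interpolation to the truncated heat trace, which is positive and inherits the spectral gap. This replaces (TWN) and (BD).
- For small times we use that the relevant distributions lie in one finite-dimensional space, independent of $K$. This replaces bounds for the global coefficients.

In §2 we fix notation and collect the results that we quote. The plan of the proof is given in §3. The model kernels are introduced in §4 and compared with the true kernel in §5. The uniform estimates and the main theorem are proved in §6.

### 1.5. Outlook

We do not compute the exponent $\delta$, and we do not claim to improve explicit error terms where these are known. Our argument does not separate discrete from continuous spectrum, so it proves neither (TWN) nor the limit multiplicity property. Strong acyclicity is used only for large times. Propositions 6.2 and 6.4 hold without it.

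## 2. Preliminaries on locally symmetric spaces and regularized traces

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $G$, $V$, $K_0$ and the choices fixed in this section, and never on $K$. We always take $R\ge1$.

### 2.1. Groups and levels

Fix a closed embedding $G\subset \mathrm{SL}_n$ over $\mathbb Q$ in which a maximal split torus is diagonal. Let $Z$ be the centre of $G$. Put
$$G_\infty=G(\mathbb R)^1,\qquad [G]=G(\mathbb Q)\backslash G(\mathbb A)^1,\qquad v=\operatorname{vol}[G].$$
Measures are normalized so that $\operatorname{vol}X(K)=v/\operatorname{vol}K$.

Let $o\in X$ be the base point. Write $|g|=\operatorname{dist}(o,go)$ and $B_R=\{g\in G_\infty:|g|\le R\}$. The volume of $B_R$ and the entries of its elements are bounded by $e^{CR}$. Conversely, an element of $G_\infty$ with entries bounded by $e^R$ lies in $B_{CR}$.

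From now on $K$ is an open subgroup of $K_0$ which is neat in the sense of [Pi, §0.6]. We use neatness in the following form. If $\gamma\in G(\mathbb Q)$ and some element of $K$ have the same eigenvalues at every prime, then the eigenvalues of $\gamma$ generate a torsion-free group. Subgroups of principal congruence subgroups of level at least $3$ are neat.

Let $G_1,\dots,G_m$ be the $\mathbb Q$-simple factors of the adjoint group, and write $g^{(i)}$ for the image of $g\in G$ in $G_i$. Let $\widetilde G_i$ be the simply connected cover of $G_i$, with its natural map $\pi_i:\widetilde G_i\to G$. The preimage in $\widetilde G_i(\mathbb A_f)$ of $K_0^{(i)}$ is compact. We choose a matrix realization of $\widetilde G_i$ for which this preimage lies in $\widetilde G_i(\widehat{\mathbb Z})$.

**Definition 2.1.** For $1\le i\le m$, let $N_i$ be the least $N$ such that $\pi_i^{-1}(K)$ contains the principal congruence subgroup of level $N$ in $\widetilde G_i(\widehat{\mathbb Z})$. Put
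$$N_0=\inf\{e^{|z|}:1\ne z\in Z(\mathbb Q)\cap K\},\qquad \operatorname{lev}(K)=\min(N_0,N_1,\dots,N_m).$$

**Example 2.2.** Suppose that $K_j\to1$. No fixed non-trivial group lies in infinitely many $K_j$, so $N_i\to\infty$ for $i\geq 1$. A non-trivial integral matrix congruent to $1$ modulo $N$ has an entry of size at least $N-1$, so $N_0\to\infty$ as well.

If $G$ is almost $\mathbb Q$-simple and simply connected, then $N_0=\infty$ and $\operatorname{lev}(K)$ is the usual level. In this case $\operatorname{vol}X(K)\le C\operatorname{lev}(K)^C$.

### 2.2. The heat kernel

**Assumption 2.3.** The representation $V$ carries an admissible inner product. No irreducible constituent of its restriction to the Lie algebra of $G_\infty$ is isomorphic to its twist by the Cartan involution.

Let $\Delta_p$ be the Hodge Laplacian on $V$-valued $p$-forms. There is $\eta>0$ such that $\Delta_p\ge\eta$ on $\Gamma\backslash X$ for every discrete torsion-free $\Gamma\subset G_\infty$.

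Indeed, by Kuga's formula $\Delta_p$ is a difference of Casimir operators. The proof of [BV, Lemma 4.1] bounds this difference from below on every irreducible unitary representation that contributes to $p$-forms, and one decomposes $L^2(\Gamma\backslash G_\infty)$ into irreducibles. If a constituent differs from its twist only on the centre, the gap comes from its non-trivial real character on the Euclidean factor.

Fix $p$. The heat operator on $X$ is convolution with a matrix-valued function on $G_\infty$, whose trace we call $h_t$. The pointwise trace of the heat kernel of $\Gamma\backslash X$ at $go$ is $\sum_\gamma h_t(g^{-1}\gamma g)$. By the spectral theorem it is the Laplace transform of a positive measure on $[\eta,\infty)$. Hence
$$0\le\sum_{\gamma\in\Gamma}h_t(g^{-1}\gamma g)\le e^{-\eta(t-1)}\sum_{\gamma\in\Gamma}h_1(g^{-1}\gamma g),\qquad t\ge1.\tag{2.1}$$

Let $\mathcal S$ be the space of smooth functions on $G_\infty$ whose left-invariant derivatives all decay faster than every exponential of $|g|$. Put
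$$\|h\|_k=\max_D\sup_g|Dh(g)|,\qquad \|h\|=\max_D\sup_g e^{A|g|}|Dh(g)|,$$
where $D$ runs through a basis of the left-invariant operators of order at most $k$. The integer $k$ is fixed in §5. The number $A$ is then taken larger by at least $1$ than the finitely many constants that occur below in factors $e^{CR}$.

Finite propagation speed [CGT] gives $|Dh_t(g)|\le C(1+t^{-C})e^{-c|g|^2/t}$ for all $t>0$. If $\chi\in C_c^\infty(G_\infty)$ equals $1$ near $\{|g|=0\}$, it follows that
$$\|h_t\|\le e^{Ct}\quad(t\ge1),\qquad \|(1-\chi)h_t\|\le Ce^{-c/t}\quad(t\le1).\tag{2.2}$$

**Remark 2.4.** Smoothing the characteristic functions of the shells $R-1\le|g|<R$ by convolution gives a partition of unity with uniformly bounded derivatives. Suppose that a linear functional is bounded by $be^{CR}\|h\|_k$ on functions supported in $B_R$. Summing over the shells extends it to $\mathcal S$, with the bound $Cb\|h\|$.

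### 2.3. Reduction theory

Fix a minimal parabolic subgroup $P_0=M_0U_0$ with $M_0$ centralizing the diagonal split torus, and an admissible maximal compact subgroup $\mathbf K\subset G(\mathbb A)$. Let $H_0:G(\mathbb A)^1\to\mathfrak a$ be the Iwasawa projection, where $\mathfrak a=\mathfrak a_0^G$ has dimension $r$. Let $\Pi$ be the set of simple roots and $\rho$ the half-sum of the positive roots with multiplicities.

Parabolic subgroups $P=M_PU_P$ are always standard. We write $\Pi^P$ and $\widehat\Pi^P$ for the simple roots and fundamental weights of $M_P$, and $\mathfrak a_P\subset\mathfrak a$ for the common kernel of $\Pi^P$. The symbols $\tau_{P_1}^P$ and $\widehat\tau_P$ denote Arthur's characteristic functions of the cones on which the relevant simple roots, respectively fundamental weights, are positive.

Fix the usual Siegel data, a point $T_1\in\mathfrak a$ and a compact set $\omega\subset U_0(\mathbb A)M_0(\mathbb A)^1$. Let $F^P(\cdot,T)$ be the characteristic function of the union of the sets $P(\mathbb Q)\,\omega\, e^H\mathbf K$ over all $H$ with
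$$\alpha(H-T_1)>0\quad(\alpha\in\Pi^P),\qquad \varpi(H-T)\le0\quad(\varpi\in\widehat\Pi^P).\tag{2.3}$$
In these coordinates the Haar measure contains the factor $e^{-2\rho(H)}dH$. We use the following facts from [Ar78, §§5–6], see also [Ar05, §8].

**(R1)** For sufficiently regular $T$ and every $P$,
$$\sum_{P_1\subset P}\ \sum_{\xi\in P_1(\mathbb Q)\backslash P(\mathbb Q)}F^{P_1}(\xi x,T)\,\tau_{P_1}^P(H_0(\xi x)-T)=1.$$

**(R2)** One has $\tau_{P_1}^P\widehat\tau_P=\sum_{P_2\supset P}\sigma_{P_1}^{P_2}$ for certain characteristic functions $\sigma_{P_1}^{P_2}$ on $\mathfrak a_{P_1}$. Here $\sigma_G^G=1$, and $\sigma_P^P=0$ for $P\ne G$. If $P_1\ne P_2$ and $\sigma_{P_1}^{P_2}(H)\ne0$ with $H\in\mathfrak a_{P_1}$, then the numbers $\alpha(H)$, $\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}$, are positive and their maximum is at least $c\|H\|$.

**(R3)** For fixed $x$ and a fundamental weight $\varpi$ of $G$, the numbers $\varpi(H_0(\xi x))$, $\xi\in G(\mathbb Q)$, are bounded above.

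### 2.4. Regularized trace and analytic torsion

For $f\in C_c^\infty(G(\mathbb A)^1)$ put
$$\kappa_P(x)=\int_{U_P(\mathbb Q)\backslash U_P(\mathbb A)}\ \sum_{\gamma\in P(\mathbb Q)}f(x^{-1}\gamma ux)\,du,\tag{2.4}$$
$$k^T(x)=\sum_P(-1)^{\dim\mathfrak a_P}\sum_{\xi\in P(\mathbb Q)\backslash G(\mathbb Q)}\kappa_P(\xi x)\,\widehat\tau_P(H_0(\xi x)-T).\tag{2.5}$$
For sufficiently regular $T$, the integral of $k^T$ over $[G]$ is a polynomial in $T$ [Ar78, Ar81]. Its value at a distinguished point $T_0$ is the geometric side $J_{\rm geo}(f)$. Our proofs work for any fixed $T_0$.

By [FL16], $J_{\rm geo}$ extends continuously to the right $K$-invariant functions all of whose derivatives are integrable. Following [MM23], define
$$\operatorname{Tr}_{\rm reg}e^{-t\Delta_p}=\frac{J_{\rm geo}(h_t\otimes 1_K)}{\operatorname{vol}K}.$$
For each neat $K$, this has a complete expansion as $t\to0$ in terms $t^{j/2}(\log t)^i$, with $j\ge-\dim X$ and $0\le i\le r$ [MM23, Theorem 1.1]. It decays exponentially as $t\to\infty$ [MM23, Theorem 1.2].

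For a function $\vartheta$ with these two properties put
$$\mathcal M(\vartheta)=\operatorname*{FP}_{z=0}\ \frac1{z\Gamma(z)}\int_0^\infty t^{z-1}\vartheta(t)\,dt,$$
where FP is the constant Laurent coefficient of the meromorphic continuation. Recalling that $h_t$ depends on $p$, we have
$$\log T_{X(K)}(V)=\frac12\sum_p(-1)^pp\,\mathcal M\bigl(\operatorname{Tr}_{\rm reg}e^{-t\Delta_p}\bigr),\qquad t_X^{(2)}(V)=\frac12\sum_p(-1)^pp\,\mathcal M\bigl(h_t(1)\bigr).\tag{2.6}$$

## 3. Outline of the argument

We truncate along the ray $T(s)=T_0+sT_*$, where $\alpha(T_*)=1$ for all $\alpha\in\Pi$. Fix $s_0\ge1$ such that $T(s)$ is sufficiently regular for $s\ge s_0$.

The regularized trace is the value of a polynomial at $s=0$, whereas geometric information is available only for large $s$. The two are linked by the inequality
$$\max_{[0,2a]}|Q|\le C_r\max_{[a,2a]}|Q|,\qquad a>0,\quad\deg Q\le r.\tag{3.1}$$
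It follows from the equivalence of norms for $a=1$ and a rescaling. In particular, $C_r$ does not depend on $a$.

*Step 1.* We attach a model kernel to each boundary face. The levels $N_i$ can have very different sizes, so we do this for every subset of the simple factors.

*Step 2.* We show that the models describe the kernel up to an error that vanishes to high order at the faces. For the heat kernel at time $t\geq1$, the truncated trace is then close to a polynomial once $s$ exceeds a multiple of $t+\log N$, where $N$ is the largest level involved.

*Step 3.* We estimate the truncated trace at this height, by counting lattice points for moderate times and by (2.1) for large times. Then we return to $s=0$ with (3.1).

## 4. Step 1: Model kernels at the boundary faces

Let $f=h\otimes1_K$ and $S\subset\{1,\dots,m\}$. Consider the normal subgroup
$$G_S=\{g\in G: g^{(i)}=1\text{ for all }i\notin S\}.$$
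Let $\Pi_S$ be the set of simple roots belonging to the factors in $S$. Let $\mathcal P_S$ be the set of $P$ with $\Pi\setminus\Pi^P\subset\Pi_S$, so that $U_P\subset G_S$ for $P\in\mathcal P_S$.

We write $H=H_S+H'$, where $H_S$ is in the span of the coroots of $\Pi_S$ and $H'$ is in the span of the other simple coroots. The element $e^{H'}$ centralizes $G_S$. If $m=1$, the only cases are $G_S=Z$ and $G_S=G$.

**Definition 4.1.** For $P\in\mathcal P_S$, the *model kernel* $\kappa_{P,S}$ is given by (2.4) with $\gamma$ restricted to $(P\cap G_S)(\mathbb Q)$. We write $\kappa_S=\kappa_{G,S}$. We define $k_S^T$ by (2.5), using the kernels $\kappa_{P,S}$ and summing over $P\in\mathcal P_S$.

The model kernel is left invariant under $P(\mathbb Q)U_P(\mathbb A)$ and under $e^{H'}$. Unfolding the integral to $U_P(\mathbb A)$ shows that
$$\kappa_{P,S}(e^Hx)=e^{2\rho(H)}\kappa_{P,S}(x),\qquad H\in\mathfrak a_P.\tag{4.1}$$
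Thus the model, regarded as a density, is translation invariant in the Euclidean variables $\mathfrak a_P$.

### The truncated trace

Add to $T(s)$ a vector tending to infinity in the positive chamber of the factors outside $S$. For $P\in\mathcal P_S$, the functions $F^P$ increase to a limit $F_S^P(\cdot,s)$. It is described by (2.3) with the upper bounds outside $S$ omitted. We put $F_S=F_S^G$ and
$$I_S(s;h)=\int_{[G]}F_S(x,s)\,\kappa_S(x)\,dx.$$

In this limit the terms of (R1) with $P_1\notin\mathcal P_S$ disappear, by (R3). So (R1) holds for the functions $F_S^{P_1}$, with all parabolic subgroups in $\mathcal P_S$. Inserting it into the definition of $k_S^T$ and using (R2), we get
$$k_S^{T(s)}(x)-F_S(x,s)\kappa_S(x)=\sum_{\substack{P_1\subsetneq P_2\\P_1\in\mathcal P_S}}\ \sum_{\xi\in P_1(\mathbb Q)\backslash G(\mathbb Q)}F_S^{P_1}(\xi x,s)\,\sigma_{P_1}^{P_2}\bigl(H_0(\xi x)-T(s)\bigr)\,E_{P_1}^{P_2}(\xi x),\tag{4.2}$$
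where
$$E_{P_1}^{P_2}=\sum_{P_1\subset P\subset P_2}(-1)^{\dim\mathfrak a_P}\kappa_{P,S}.$$

### Rational points near a face

In the next two lemmas we fix a compact set $\Omega_f\subset G(\mathbb A_f)$ and a number $C_0$. The constants may depend on both. Put
$$\mathcal N(H,R)=\{\gamma\in G(\mathbb Q)\cap\Omega_f: e^{-H}\gamma e^H\in B_R\}.$$

**Lemma 4.2.** *If $\alpha(H)\ge-C_0$ for all $\alpha\in\Pi$, then $\#\mathcal N(H,R)\le e^{CR+2\rho(H)}$.*

*Proof.* After a bounded shift, $H$ is dominant. Cover $B_R\times\Omega_f$ by $e^{CR}$ left translates of $W\times G(\widehat{\mathbb Z})$, where $W$ is a small neighbourhood of $1$.

Suppose that the conjugates of $\gamma$ and $\gamma'$ lie in the same translate. Then $u=\gamma^{-1}\gamma'$ is integral, and the entries of $e^{-H}(u-1)e^H$ have absolute value less than $1$. So every non-zero entry of $u-1$ is strictly contracted by this conjugation. It follows that $e^{-bH}ue^{bH}\to1$ as $b\to\infty$, and hence $u\in U_0(\mathbb Q)$.

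Now $\log u$ lies in a fixed lattice, and its component in the root space of $\beta$ is at most $Ce^{\beta(H)}$. There are at most $Ce^{2\rho(H)}$ such elements. ∎

**Lemma 4.3.** *Let $P_1\subset P$, and suppose that $\alpha(H)\ge-C_0$ for $\alpha\in\Pi^P$. Let $\gamma\in P(\mathbb Q)$ and $u\in U_P(\mathbb A)$ satisfy $e^{-H}\gamma ue^H\in B_R\times\Omega_f$. If $\gamma\notin P_1(\mathbb Q)$, then $\alpha(H)\le CR$ for some $\alpha\in\Pi^P\setminus\Pi^{P_1}$.*

*Proof.* For some $\alpha\in\Pi^P\setminus\Pi^{P_1}$, the element $\gamma$ is not in the maximal parabolic subgroup $Q$ with $\Pi^Q=\Pi\setminus\{\alpha\}$. Let $w$ be a rational generator of the top exterior power of $\operatorname{Lie}U_Q$, inside the exterior algebra of $\operatorname{Lie}G$. Let $\lambda$ be its weight. The line through $w$ has stabilizer $Q$, and $u$ fixes $w$.

Since $\gamma\in P(\mathbb Q)\setminus Q(\mathbb Q)$, the vector $\gamma w$ has a non-zero component $w'$ of weight $\lambda-\beta$, where $\beta$ is a sum of roots from $\Pi^P$ that includes $\alpha$. The condition at the finite places bounds the denominators of $w'$, so $|w'|\ge c$. The condition at infinity gives $e^{\beta(H)}|w'|\le e^{CR}$. Finally, $\beta(H)\ge\alpha(H)-C$. ∎

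Modulo $G(\mathbb Q)$, a point with $F_S(x,s)=1$ has the form $x=e^Hy$. Here $y$ lies in a fixed compact set, all $\alpha(H)$ are bounded below, and $\|H_S\|\le Cs$. If $h$ is supported in $B_R$, then Lemma 4.2 applied to $H_S$ gives
$$|\kappa_S(e^Hy)|\,e^{-2\rho(H)}\le e^{CR}\|h\|_0\,e^{-2\rho(H')}.\tag{4.3}$$
The last factor is integrable in $H'$. With Remark 2.4 we obtain
$$|I_S(s;h)|\le Cs^r\|h\|,\qquad h\in\mathcal S,\quad s\ge s_0.\tag{4.4}$$

## 5. Step 2: Comparison of the kernel with its models

Put $N_S=\max_{i\in S}N_i$, with $N_\emptyset=1$.

**Theorem 5.1.** *For every $S$ and $h\in\mathcal S$ there is a polynomial $J_S(s;h)$ in $s$, of degree at most $r$, such that*
$$|J_S(s;h)-I_S(s;h)|\le CN_S^C\,e^{-s}\|h\|,\qquad s\ge s_0.$$
*For $S=\{1,\dots,m\}$ we have $J_S(0;h)=J_{\rm geo}(h\otimes1_K)$. For $S=\emptyset$ the polynomial is the constant $v\sum_{z\in Z(\mathbb Q)\cap K}h(z)$.*

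*Proof.* Suppose first that $h$ is supported in $B_R$ and that $s\ge C_1R$, where $C_1$ is a large constant. We define $J_S(s;h)=\int_{[G]}k_S^{T(s)}$ and estimate the term of (4.2) belonging to a pair $P_1\subsetneq P_2$.

*The region of integration.* Unfold the sum over $\xi$, and represent a point of the support by an element of $\omega e^H\mathbf K$ as in (2.3).

Consider the projection of $(H-T(s))_S$ to the span of the coroots of $\Pi^{P_1}$. It has norm at most $Cs$, and its coefficients with respect to these coroots are non-positive. Distinct simple roots satisfy $\alpha(\beta^\vee)\le0$. Together with (R2), this gives
$$\alpha(H)>\alpha(T(s))\ge s-C\qquad\text{for }\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}.$$
Let $\ell(H)$ be the largest of these numbers $\alpha(H)$. By (R2) again,
$$\ell(H)\ge s-C,\qquad\|H_S\|\le C\ell(H).\tag{5.1}$$

All roots in $\Pi^{P_2}$ are bounded below on $H$. So our point can be written as $ue^{H'}e^{H_S}y$, with $u\in U_{P_2}(\mathbb A)$ and $y$ in a fixed compact set. The first two factors do not change $E_{P_1}^{P_2}$. We may therefore evaluate at $x=e^{H_S}y$.

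*Reduction to one fibre.* By Lemma 4.3 and the choice of $C_1$, only elements $\gamma\in P_1(\mathbb Q)$ contribute to $\kappa_{P,S}(x)$ when $P_1\subset P\subset P_2$. Hence $\kappa_{P,S}(x)$ is the mean over $U_P(\mathbb Q)\backslash U_P(\mathbb A)$ of the single function
$$\Phi(u)=\sum_{\gamma\in(P_1\cap G_S)(\mathbb Q)}f(x^{-1}\gamma ux).$$
This sum has at most $e^{CR+C\ell(H)}$ non-zero terms. Indeed, $u$ may be taken in a fixed compact set, and then $\gamma$ has bounded denominators and entries at most $e^{CR+C\|H_S\|}$.

Choose $\alpha\in\Pi^{P_2}\setminus\Pi^{P_1}$ with $\alpha(H)=\ell(H)$. Group the terms of $E_{P_1}^{P_2}$ into pairs $P\subsetneq P'$ with $\Pi^{P'}=\Pi^P\cup\{\alpha\}$. For such a pair put $U=U_P\cap M_{P'}$ and
$$\Psi(u)=\int_{U_{P'}(\mathbb Q)\backslash U_{P'}(\mathbb A)}\Phi(u'u)\,du',\qquad u\in U(\mathbb Q)\backslash U(\mathbb A).$$
Then $\kappa_{P',S}(x)=\Psi(1)$, while $\kappa_{P,S}(x)$ is the mean of $\Psi$.

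*The estimate on the fibre.* The group $U$ belongs to a factor in $S$, and $y$ stays in a compact set. Hence $\Psi$ is right invariant under a congruence subgroup of $U(\mathbb A_f)$ of level at most $CN_S$. It descends to a connected compact nilmanifold which covers a fixed one with degree at most $CN_S^C$. The diameter of this nilmanifold is therefore at most $CN_S^C$.

A function of mean zero is bounded by the diameter times the supremum of its gradient. Every left-invariant derivative of $\Psi$ has mean zero. Iterating $k$ times gives
$$|\kappa_{P',S}(x)-\kappa_{P,S}(x)|\le(CN_S^C)^k\sup|Y_1\cdots Y_k\Psi|,$$
where the supremum is also taken over unit vectors $Y_i\in\operatorname{Lie}U(\mathbb R)$.

Differentiating $\Psi$ along $Y$ amounts to differentiating $h$ along $\operatorname{Ad}(x_\infty^{-1})Y$. Every root of $U$ is a sum of roots from $\Pi^{P_2}$ that includes $\alpha$. So this vector has norm at most $Ce^{-\ell(H)}$. We conclude that
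$$|E_{P_1}^{P_2}(x)|\le(CN_S^C)^k\,e^{CR}\,e^{(C-k)\ell(H)}\|h\|_k,\tag{5.2}$$
where the constants in the exponents do not depend on $k$. In other words, the error vanishes to infinite order in the boundary defining function $e^{-\ell(H)}$.

Fix $k$ large. Integrating (5.2) against $e^{-2\rho(H)}dH$ and using (5.1), we obtain
$$|J_S(s;h)-I_S(s;h)|\le N_S^C\,e^{CR}e^{-s}\|h\|_k.\tag{5.3}$$

*Polynomial dependence on $s$.* We use Arthur's argument [Ar81, §2]. There are functions $\Gamma'_Q(\cdot,T')$ of compact support on $\mathfrak a_Q$, whose integrals are polynomials in $T'$ of degree $\dim\mathfrak a_Q$, such that
$$\widehat\tau_P(H-T')=\sum_{Q\supset P}(-1)^{\dim\mathfrak a_Q}\,\widehat\tau_P^Q(H)\,\Gamma_Q'(H,T').$$
Substituting this into the definition of $k_S^T$ gives
$$k_S^{T+T'}(x)=\sum_{Q\in\mathcal P_S}\ \sum_{\xi\in Q(\mathbb Q)\backslash G(\mathbb Q)}\Gamma_Q'(H_0(\xi x)-T,T')\,k_S^{Q,T}(\xi x),$$
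where $k_S^{Q,T}$ is defined like $k_S^T$, with $Q$ in place of $G$.

Fix $T$ far out on our ray. The function $k_S^{Q,T}$ is integrable over $M_Q(\mathbb Q)\backslash M_Q(\mathbb A)^1\times\mathbf K$, by the preceding estimate for pairs with $P_2\subset Q$. By (4.1), its dependence on $\mathfrak a_Q$ cancels the factor $e^{-2\rho}$ in the measure. So the term of $Q$ integrates to a constant times $\int\Gamma'_Q(H,T')\,dH$. Hence $J_S(s;h)$ is a polynomial of degree at most $r$, and we use it for all $s$.

*Removal of the support condition.* Let $s_0\le s\le C_1R$. By (4.3) and (5.3), the polynomial is bounded by $N_S^Ce^{CR}\|h\|_k$ on $[C_1R,2C_1R]$. By (3.1) a bound of the same form holds at $s$, and by (4.3) it holds for $I_S(s;h)$ too. Since $e^{-s}\ge e^{-C_1R}$, the estimate (5.3) is valid for all $s\ge s_0$ after enlarging $C$.

Remark 2.4 now extends the polynomial and the estimate to $\mathcal S$. For $S=\{1,\dots,m\}$, the value at $s=0$ agrees with $J_{\rm geo}$ by the continuity recalled in §2.4. For $S=\emptyset$ we have $\mathcal P_S=\{G\}$, $F_S=1$ and $G_S=Z$, which gives the last assertion. ∎

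## 6. Step 3: Uniform estimates in level and time

The dependence on the level is controlled by the following result.

**Theorem 6.1 (Counting Theorem).** *There is $\delta>0$ such that for $j\in S$ and $s\ge s_0$,*
$$\int_{[G]}F_S(x,s)\,\#\{\gamma\in G_S(\mathbb Q):\gamma^{(j)}\ne1,\ x^{-1}\gamma x\in B_R\times K\}\,dx\le e^{CR}s^rN_j^{-\delta}.$$

Its proof occupies §6.1. We first derive Theorem 1.2 from it, allowing $\delta$ to decrease from one statement to the next. Number the factors so that $N_1\le\dots\le N_m$, and put
$$S_j=\{1,\dots,j\},\qquad D_K(h)=J_{\rm geo}(h\otimes1_K)-v\,h(1).$$

**Proposition 6.2.** *For $h\in\mathcal S$ and $1\le j\le m$,*
$$|J_{S_j}(0;h)-J_{S_{j-1}}(0;h)|\le CN_j^{-\delta}\|h\|.\tag{6.1}$$
*Moreover, $|D_K(h)|\le C\operatorname{lev}(K)^{-\delta}\|h\|$.*

*Proof.* Write
$$I_{S_j}-I_{S_{j-1}}=\int_{[G]}F_{S_j}\,(\kappa_{S_j}-\kappa_{S_{j-1}})-\int_{[G]}(F_{S_{j-1}}-F_{S_j})\,\kappa_{S_{j-1}}.$$
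By Theorem 6.1 and Remark 2.4, the first integral is bounded by $Cs^rN_j^{-\delta}\|h\|$.

On the support of the second integrand, an upper bound in (2.3) fails for the factor $j$. With $H'$ taken relative to $S_{j-1}$, this means that $2\rho(H')\ge cs-C$. By (4.3), the second integral is bounded by $Cs^re^{-cs}\|h\|$.

Theorem 5.1 now yields
$$|J_{S_j}(s;h)-J_{S_{j-1}}(s;h)|\le C\bigl(s^rN_j^{-\delta}+s^re^{-cs}+N_j^Ce^{-s}\bigr)\|h\|.$$
Applying (3.1), with $a$ a large multiple of $\log(2N_j)$, proves (6.1).

It remains to sum (6.1) over $j$ and to treat the centre. Lemma 4.2 with $H=0$ gives
$$|J_\emptyset(0;h)-v\,h(1)|\le C\|h\|\sum_{1\ne z\in Z(\mathbb Q)\cap K}e^{-A|z|}\le CN_0^{-1}\|h\|.\qquad∎$$

**Proposition 6.3 (Large times).** *For $t\ge1$, uniformly in $K$,*
$$|D_K(h_t)|\le Ct^re^{-\eta t}.$$

*Proof.* Let $S=\{i:N_i\le e^{bt}\}$, where $b$ is a large constant. This is one of the sets $S_j$. By (6.1) and (2.2),
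$$|J_{\rm geo}(h_t\otimes1_K)-J_S(0;h_t)|\le Ce^{-\delta bt}e^{Ct}\le Ce^{-\eta t}.$$

For $x=(x_\infty,x_f)$, the group $\Gamma=G_S(\mathbb Q)\cap x_fKx_f^{-1}$ is discrete and torsion-free. For $h=h_t$, the value $\kappa_S(x)$ is the pointwise heat trace of $\Gamma\backslash X$ at $x_\infty$. So (2.1) and (4.4) give
$$0\le I_S(s;h_t)\le e^{-\eta(t-1)}I_S(s;h_1)\le Cs^re^{-\eta t}.$$

Since $N_S\le e^{bt}$, Theorem 5.1 and (2.2) show that
$$|J_S(s;h_t)|\le Cs^re^{-\eta t}+Ce^{C(b+1)t-s}.$$
For a sufficiently large constant $b'$, the right side is at most $Ct^re^{-\eta t}$ on $[b't,2b't]$. By (3.1) the same bound holds at $s=0$.

Finally, $0\le h_t(1)\le Ce^{-\eta t}$ by (2.1) for the trivial group. ∎

We turn to small times. A monic integer polynomial of degree $n$ with bounded roots belongs to a finite set. By Kronecker's theorem we can therefore fix $\varepsilon_0>0$ with the following property. If $|g|<\varepsilon_0$ and the characteristic polynomial of $g$ has integer coefficients, then the eigenvalues of $g$ are roots of unity.

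Put $\mathcal U=\{g\in G_\infty:|g|<\varepsilon_0\}$, and choose the cutoff $\chi$ in (2.2) with support in $\mathcal U$.

**Proposition 6.4 (Small times).** *We have*
$$\left|\operatorname*{FP}_{z=0}\ \frac1{z\Gamma(z)}\int_0^1t^{z-1}D_K(\chi h_t)\,dt\right|\le C\operatorname{lev}(K)^{-\delta}.$$

*Proof.* Let $h\in C_c^\infty(\mathcal U)$. Suppose that $x^{-1}\mu ux\in\mathcal U\times K$, with $\mu\in M_P(\mathbb Q)$ and $u\in U_P(\mathbb A)$. At every place this element has the characteristic polynomial of $\mu$. That polynomial is integral because $K$ is compact. Its roots are therefore roots of unity, and they equal $1$ because $K$ is neat. Hence $J_{\rm geo}(h\otimes1_K)$ reduces to its unipotent contribution.

By [Ar85, Theorem 8.1], the unipotent contribution is a finite linear combination of weighted unipotent orbital integrals over a finite set of places. The splitting formula [Ar05, §18] separates the real place from the others. Thus $h\mapsto J_{\rm geo}(h\otimes1_K)$ is a linear combination of the real distributions
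$$h\longmapsto J_M^{M_Q}(u,h_Q).$$
Here $M\supset M_0$ is a rational Levi subgroup, $Q\supset M$ is a rational parabolic subgroup, not necessarily standard, $h_Q$ is the constant term, and $u$ is a unipotent conjugacy class of $M(\mathbb R)$. There are finitely many such triples $(M,Q,u)$, and only the coefficients depend on $K$.

Consequently the restrictions of all the $D_K$ to $C_c^\infty(\mathcal U)$ span a finite-dimensional space $\mathcal D$. Choose $\varphi_1,\dots,\varphi_l\in C_c^\infty(\mathcal U)$ such that $\sum_i|D(\varphi_i)|$ is a norm on $\mathcal D$. By Proposition 6.2, the norm of $D_K$ is at most $C\operatorname{lev}(K)^{-\delta}$.

By (2.2) and Proposition 6.2, $D_K(\chi h_t)=D_K(h_t)+O(e^{-c/t})$. So $D_K(\chi h_t)$ has an expansion as in §2.4, and by linearity so does $D(\chi h_t)$ for every $D\in\mathcal D$. The finite part in the statement thus defines a linear functional on $\mathcal D$. It is bounded because $\mathcal D$ has finite dimension. ∎

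**Corollary 6.5.** *Under Assumption 2.3, every neat open $K\subset K_0$ satisfies*
$$\left|\frac{\log T_{X(K)}(V)}{\operatorname{vol}X(K)}-t_X^{(2)}(V)\right|\le C\operatorname{lev}(K)^{-\delta}.$$

*Proof.* By (2.6), the difference equals $\frac1{2v}\sum_p(-1)^pp\,\mathcal M(D_K(h_t))$. Each $\mathcal M(D_K(h_t))$ is the sum of the finite part in Proposition 6.4 and of
$$\int_0^1D_K\bigl((1-\chi)h_t\bigr)\frac{dt}t+\int_1^\infty D_K(h_t)\frac{dt}t.$$
The first integral is $O(\operatorname{lev}(K)^{-\delta})$ by Proposition 6.2 and (2.2). For $t\ge1$, Propositions 6.2 and 6.3 give
$$|D_K(h_t)|\le C\min\bigl(\operatorname{lev}(K)^{-\delta}e^{Ct},\ t^re^{-\eta t}\bigr).$$
Split the second integral at $t=1+c\log\operatorname{lev}(K)$, with $c$ small. Both parts are bounded by a negative power of the level. ∎

Together with Example 2.2, this proves Theorem 1.2.

### 6.1. Proof of the counting theorem

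Write $N=N_j$, $\pi=\pi_j$ and $\mathfrak g_j=\operatorname{Lie}G_j$. Fix a lattice $\Lambda\subset\mathfrak g_j$ whose completions $\Lambda_p$ are stable under $\widetilde G_j(\mathbb Z_p)$. For $z\in\widetilde G_j(\widehat{\mathbb Z})$, let $\lambda_p(z)$ be the supremum of the integers $l$ such that
$$(\operatorname{Ad}z_p-1)\operatorname{pr}_{\mathfrak h}\Lambda_p\subset p^l\Lambda_p$$
for some non-zero ideal $\mathfrak h\subset\mathfrak g_j\otimes\mathbb Q_p$. Here $\operatorname{pr}_{\mathfrak h}$ is the projection along the complementary ideal. We use the following theorem of Finis and Lapid for the simply connected group $\widetilde G_j$.

**Theorem 6.6** ([FL18a, §5]). *There are $C>0$ and $0<\varepsilon\le1$ such that, for every open subgroup $K'\subset\widetilde G_j(\widehat{\mathbb Z})$ of level $N=\prod p^{n_p}$ and every $z\in\widetilde G_j(\widehat{\mathbb Z})$,*
$$\operatorname{vol}\{g\in\widetilde G_j(\widehat{\mathbb Z}):[g,z]\in K'\}\le C\Bigl(\prod_{p\mid N,\ \lambda_p(z)<\varepsilon n_p}p^{n_p}\Bigr)^{-\varepsilon}.$$

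#### Averaging over the level

Fix an open subgroup $K_*\subset\widetilde G_j(\widehat{\mathbb Z})$ whose image lies in $\mathbf K\cap K_0$. Since $F_S$ is right $\mathbf K$-invariant, we may replace $x$ by $x\pi(g)$ in the counting function and average over $g\in K_*$. Afterwards we write $x=e^Hy$ as in (4.3).

For a suitable fixed $\Omega_f$, each contributing $\gamma$ lies in $\mathcal N(H_S,CR)$. It is counted with weight at most
$$w(\gamma)=\operatorname{vol}\{g\in K_*:\pi(g)^{-1}y_f^{-1}\gamma y_f\pi(g)\in K\},$$
where $K_*$ has volume one. It suffices to prove that
$$\sum_{\gamma\in\mathcal N(H_S,CR),\ \gamma^{(j)}\ne1}w(\gamma)\le e^{CR+2\rho(H_S)}N^{-\delta}.\tag{6.2}$$
Integration against $e^{-2\rho(H)}dH$ then gives the theorem, as in (4.4).

Let $e_j$ be the order of the centre of $\widetilde G_j$. The element $(\gamma^{(j)})^{e_j}$ lifts to some $\widetilde\gamma\in\widetilde G_j(\mathbb Q)$, because the obstruction lies in a Galois cohomology group killed by $e_j$.

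Suppose that $w(\gamma)>0$, and choose $g_0$ in the set defining it. Let $z\in K$ and $\widetilde z$ be the conjugates of $\gamma$ and $\widetilde\gamma$ by $y_f\pi(g_0)$. By the choices in §2.1, $\widetilde z\in\widetilde G_j(\widehat{\mathbb Z})$. If $g_0g$ also lies in the defining set, then
$$\pi\bigl(g^{-1}\widetilde z\,g\,\widetilde z^{-1}\bigr)=\bigl(\pi(g)^{-1}z\,\pi(g)\bigr)^{e_j}z^{-e_j}\in K.$$
So Theorem 6.6, applied to $K'=\pi^{-1}(K)$, bounds $w(\gamma)$. It shows that either $w(\gamma)\le CN^{-\varepsilon/2}$, or the divisor
$$d=\prod_{p\mid N,\ \lambda_p(\widetilde z)\ge\varepsilon n_p}p^{\lceil\varepsilon n_p\rceil}$$
of $N$ is at least $N^{\varepsilon/2}$. By Lemma 4.2, the elements of the first kind satisfy (6.2). We call the others *exceptional*. Since $w\le1$, it remains to count them.

#### A polynomial congruence

Let $E$ be a finite Galois extension of $\mathbb Q$ over which the absolutely simple ideals of $\mathfrak g_j$ are defined. The Galois group permutes these ideals transitively. Let $Y$ run through an $E$-basis of one of them, and let $\phi$ run through a rational basis of $\mathfrak g_j^*$. Consider the finitely many regular functions
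$$q(g)=c_0\prod_{\sigma\in\operatorname{Gal}(E/\mathbb Q)}\phi\bigl((\operatorname{Ad}g^{e_j}-1)\,\sigma Y\bigr)$$
on $G$, where $c_0$ is a fixed, sufficiently divisible positive integer. They are defined over $\mathbb Q$.

Let $\gamma$ be exceptional. It is conjugate into $K$ and $\gamma^{(j)}\ne1$, so $(\gamma^{(j)})^{e_j}\ne1$ by neatness. Being rational, $\gamma^{e_j}$ then acts non-trivially on every absolutely simple ideal of $\mathfrak g_j$. Hence some $q(\gamma)$ is non-zero.

For each prime $p$, fix an embedding $E\to\overline{\mathbb Q}_p$. One of the vectors $\sigma Y$ lies in the ideal defining $\lambda_p(\widetilde z)$, after extension of scalars. The corresponding factor of $q(\gamma)$ has valuation at least $\lambda_p(\widetilde z)-c_p$, and the other factors have valuation at least $-c_p$. The constants $c_p$ are fixed and vanish for almost all $p$, because $\gamma$ and $y_f\pi(g_0)$ lie in fixed compact subsets of $G(\mathbb A_f)$.

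With a suitable $c_0$, every exceptional $\gamma$ therefore satisfies
$$q(\gamma)\ne0,\qquad q(\gamma)\equiv0\pmod d\tag{6.3}$$
for one of the functions $q$ and some divisor $d\ge N^{\varepsilon/2}$ of $N$.

#### Counting along the fibres

Put $L=N^{\varepsilon'}$, where $\varepsilon'>0$ is small and will be chosen below. We may assume that $\log L>C_2R$ for a large constant $C_2$. Otherwise $N^{\varepsilon'}\le e^{C_2R}$, and (6.2) follows from Lemma 4.2.

Define $P$ by $\Pi^P=\{\alpha:\alpha(H_S)\le\log L\}$. By Lemma 4.3, applied to $P\subset G$, every $\gamma\in\mathcal N(H_S,CR)$ lies in $P(\mathbb Q)$. Write $\gamma=\mu\exp Y$, with $\mu\in M_P(\mathbb Q)$ and $Y\in\operatorname{Lie}U_P(\mathbb Q)$.

The element $\mu$ has bounded denominators, and $e^{-H_S}\mu e^{H_S}\in B_{CR}$. It commutes with $\exp\mathfrak a_P$, so its entries are at most $L^C$.

The vector $Y$ lies in a fixed lattice, which we take to be spanned by root vectors. Its coordinates lie in a box
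$$\mathcal B=\{|Y_\beta|\le e^{CR+\beta(H_S)}\},$$
all of whose sides are at least $L$.

Let $\mu$ run through the Levi components that occur, and let $Y$ run through all lattice points of $\mathcal B$. The products $\mu\exp Y$ are distinct. They lie in a set $\mathcal N(H_S,CR)$ with larger, but fixed, $C$ and $\Omega_f$. By Lemma 4.2,
$$\#\{(\mu,Y)\}\le e^{CR+2\rho(H_S)}.\tag{6.4}$$

Fix $\mu$, $q$ and $d$ such that (6.3) has a solution. Then $Q(Y)=q(\mu\exp Y)$ is a non-zero polynomial, of degree at most a fixed number $d_0$. After enlarging $c_0$ once more, its coefficients are integers of size at most $L^C$. We now use a simple case of the determinant method of Bombieri and Pila [BP].

We claim that, in any lattice cube of side $\lfloor L\rfloor$, the solutions of $Q\equiv0\pmod d$ lie in the zero set of a non-zero real polynomial of degree at most $d_0$.

Suppose not, and let $Y_0$ be a corner of the cube. Form the matrix of values, at these solutions, of all monomials of degree at most $d_0$ in $Y-Y_0$. It has full column rank. So it has a non-zero maximal minor $M$, and $|M|\le L^C$. By Cramer's rule, $d$ divides $M$ times each coefficient of $Q(Y_0+\,\cdot\,)$.

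An integral translation does not change the greatest common divisor of the coefficients, which is therefore at most $L^C$. It follows that $N^{\varepsilon/2}\le d\le L^C=N^{C\varepsilon'}$, with $C$ independent of $\varepsilon'$. We choose $\varepsilon'<\varepsilon/(2C)$ and reach a contradiction. This proves the claim. When $P=G$ there are no variables, and the claim says that there are no solutions.

A non-zero polynomial of bounded degree vanishes on a proportion at most $C/L$ of the lattice points of such a cube. Since the sides of $\mathcal B$ are at least $L$, the solutions of (6.3) form a proportion at most $C/L$ of the lattice points of $\mathcal B$.

There are finitely many functions $q$, and $N$ has at most $CN^{\varepsilon'/2}$ divisors. By (6.4), the number of exceptional elements is at most
$$e^{CR+2\rho(H_S)}N^{-\varepsilon'/2}.$$
This establishes (6.2) and completes the proof of Theorem 6.1. ∎

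## References

[ARS] P. Albin, F. Rochon, D. Sher, *Resolvent, heat kernel, and torsion under degeneration to fibered cusps*, Mem. Amer. Math. Soc. 269 (2021).

[Ar78] J. Arthur, *A trace formula for reductive groups I: terms associated to classes in $G(\mathbb Q)$*, Duke Math. J. 45 (1978).

[Ar81] J. Arthur, *The trace formula in invariant form*, Ann. of Math. 114 (1981).

[Ar85] J. Arthur, *A measure on the unipotent variety*, Canad. J. Math. 37 (1985).

[Ar05] J. Arthur, *An introduction to the trace formula*, Clay Math. Proc. 4 (2005).

[BV] N. Bergeron, A. Venkatesh, *The asymptotic growth of torsion homology for arithmetic groups*, J. Inst. Math. Jussieu 12 (2013).

[Be] T. Berland, *Asymptotic behaviour of analytic torsion and cohomological torsion for $\mathbb Q$-rank 1 arithmetic groups*, arXiv:2604.22711.

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

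[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[FL16] T. Finis, E. Lapid, *On the continuity of the geometric side of the trace formula*, Acta Math. Vietnam. 41 (2016).

[FL18a] T. Finis, E. Lapid, *An approximation principle for congruence subgroups*, J. Eur. Math. Soc. 20 (2018).

[FL18b] T. Finis, E. Lapid, *An approximation principle for congruence subgroups II: application to the limit multiplicity problem*, Math. Z. 289 (2018).

[FLM] T. Finis, E. Lapid, W. Müller, *Limit multiplicities for principal congruence subgroups of $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$*, J. Inst. Math. Jussieu 14 (2015).

[MM17] J. Matz, W. Müller, *Analytic torsion of arithmetic quotients of the symmetric space $\mathrm{SL}(n,\mathbb R)/\mathrm{SO}(n)$*, Geom. Funct. Anal. 27 (2017).

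[MM20] J. Matz, W. Müller, *Approximation of $L^2$-analytic torsion for arithmetic quotients of the symmetric space $\mathrm{SL}(n,\mathbb R)/\mathrm{SO}(n)$*, J. Inst. Math. Jussieu 19 (2020).

[MM23] J. Matz, W. Müller, *Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion*, J. Funct. Anal. 284 (2023). Numbering as in arXiv:2002.04598.

[MP] W. Müller, J. Pfaff, *The analytic torsion and its asymptotic behaviour for sequences of hyperbolic manifolds of finite volume*, J. Funct. Anal. 267 (2014).

[MR] W. Müller, F. Rochon, *On the growth of torsion in the cohomology of some arithmetic groups of $\mathbb Q$-rank one*, arXiv:2401.14205.

[Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).

[Ra] J. Raimbault, *Asymptotics of analytic torsion for hyperbolic three-manifolds*, Comment. Math. Helv. 94 (2019).

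[TV] M. Talebi, B. Vertman, *Spectral geometry on manifolds with fibred boundary metrics II: heat kernel asymptotics*, arXiv:2101.08844.

[Va] B. Vaillant, *Index and spectral theory for manifolds with generalized fibred cusps*, arXiv:math/0102072.
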